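\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\mr}{\mathbb{R}}
\newcommand{\mt}{\mathbb{T}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tb}{\tilde b}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Finite time blow-up and necessity of the Diophantine condition for forced incompressible MHD equations without viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the periodic domain $\mt^n$, a constant magnetic field $\tb$ satisfying a Diophantine condition stabilizes the incompressible magnetohydrodynamic (MHD) equations with magnetic diffusion and no viscosity: small smooth perturbations are global and decay. It has not been known whether this arithmetic condition is needed for global existence. We prove that, in every dimension $n\ge3$, it is necessary and sufficient once a small smooth body force is admitted. If $\tb$ is not Diophantine, for instance if $\tb=(0,0,1)$, then for every $m$ there is a $C^\infty$ force, compactly supported in time and arbitrarily small in $L^1_tH^m\cap L^\infty_tH^m$, which drives the fluid from rest to a finite time blow-up of the vorticity. The induction equation is unforced, and the velocity and the magnetic perturbation stay uniformly small. We also show that the number of derivatives in which smallness must be assumed is comparable to the Diophantine exponent of $\tb$, when that exponent is large.
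\end{abstract}

\noindent{\bf MSC(2020):} 35B35, 35B44, 35Q35, 76E25, 76W05.

\noindent{\bf Keywords:} Incompressible MHD equations, Diophantine condition, finite time blow-up, geometric optics.

\section{Introduction}

This paper concerns the incompressible MHD equations on $\mt^n=(\mr/2\pi\mz)^n$ with magnetic diffusion, without viscosity, and with a body force $f$:
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\nabla p=B\cdot\nabla B+f,\\
\partial_tB-\Delta B+u\cdot\nabla B=B\cdot\nabla u,\\
\nabla\cdot u=\nabla\cdot B=0,\\
u(0)=u_0,\quad B(0)=\tb+b_0.
\end{array}\right.
\end{equation}
Here $u$ is the velocity, $p$ the pressure and $B=\tb+b$ the magnetic field. The constant $\tb\in\mr^n$ is the background field. The fields $u_0$, $b_0$ and $f$ are always divergence-free and of mean zero.

If $B\equiv0$, then \eqref{mhd} is the Euler system, whose solutions can lose regularity when $n=3$. This was proved for $C^{1,\alpha}$ data by Elgindi \cite{El}, with a force of limited regularity by C\'ordoba and Mart\'inez-Zoroa \cite{CM}, with a smooth force by Alp\"oge and Buckmaster \cite{AB}, and for smooth data without force by OpenAI \cite{OAI} (see also \cite{ABC,Zheng}).

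A background field, on the other hand, has a stabilizing effect, which has been studied intensively since the work of Lin and Zhang \cite{LZ}. For \eqref{mhd}, it damps a velocity mode $k\in\mz^n$ at a rate comparable to $(\tb\cdot k)^2/|k|^2$. Near $\tb=(0,\dots,0,1)$ some modes are not damped, and the known global results impose symmetries on the data \cite{ZZ,JXY}. Chen, Zhang and Zhou \cite{CZZ} observed that no symmetry is needed under the following condition, which almost every $\tb$ satisfies for each $r>n-1$.

\medskip\noindent{\bf Diophantine condition with exponent $r$}: There is $c>0$ such that
\begin{equation}\label{dio}
|\tb\cdot k|\ge c|k|^{-r}\quad\text{for all }k\in\mz^n\setminus\{0\}.
\end{equation}

For $f=0$, they proved global existence and decay for small data in $H^{4r+7}(\mt^3)$. Zhai \cite{Zhai} treated $\mt^2$. Xie, Jiu and Liu \cite{XJL} obtained decay at the linear rate for $m>3(r+1)$ in all dimensions, and asked how much regularity global well-posedness really requires. A later refinement reads as follows.

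\medskip\noindent{\bf Theorem [Bie-Fang-Zhou, \cite{BFZ}].} {\it Let $n\ge2$, $f=0$, and let \eqref{dio} hold with $r>n-1$. If $m>2r+4+\frac n2$ is an integer and $(u_0,b_0)$ is small in $H^m$, then \eqref{mhd} has a unique global solution, and $\|(u,b)(t)\|_{H^s}\le C(1+t)^{-\frac{m-s}{2(r+1)}}$ for $0\le s\le m$.}

\medskip
Removing \eqref{dio} is singled out in \cite{BFZ} as a challenging problem. These results leave two basic questions:
\begin{enumerate}[(i)]
\item Is the Diophantine condition only responsible for decay, or can small smooth perturbations become singular without it?
\item Must the number of derivatives needed for global existence grow with $r$?
\end{enumerate}
We answer both for $n\ge3$, in the formulation that allows a small smooth force. Below, $L$ is the absolute constant fixed in Lemma \ref{kelvin}.

\begin{theorem}\label{thm1}
Let $n\ge3$ and let $m\ge0$ be an integer. Assume that $\tb$ does not satisfy \eqref{dio} with $r=m+2n+1+L$. Then for every $\varepsilon>0$ there are $T_*<\infty$ and a force $f\in C_c^\infty((0,\infty)\times\mt^n)$ with
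\begin{equation}\label{smallf}
\int_0^\infty\|f(t)\|_{H^m}\,dt+\sup_{t\ge0}\|f(t)\|_{H^m}\le\varepsilon
\end{equation}
such that the solution of \eqref{mhd} with $u_0=b_0=0$ is smooth on $[0,T_*)\times\mt^n$, satisfies $|u|+|b|\le\varepsilon$ there, and
\[
\limsup_{t\uparrow T_*}\big|(\nabla u-\nabla u^T)(t,0)\big|=\infty .
\]
\end{theorem}

This yields an exact description of the fields that prevent singularities.

\begin{theorem}\label{thm2}
Let $n\ge3$ and $\tb\in\mr^n$. The following are equivalent.
\begin{enumerate}[(a)]
\item $\tb$ satisfies \eqref{dio} for some $r$.
\item There are an integer $m\ge0$ and $\varepsilon>0$ such that \eqref{mhd} has a global smooth solution for all smooth $u_0,b_0,f$ with $\|(u_0,b_0)\|_{H^m}+\int_0^\infty\|f(t)\|_{H^m}\,dt\le\varepsilon$.
\end{enumerate}
In that case, the least admissible $m$ in (b), denoted $m_*$, and the infimum $r_*$ of the exponents in (a) satisfy
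\[
r_*-2n-1-L\le m_*\le 2r_*+5+\tfrac n2 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm1} applies with every $m$ to $\tb=(0,0,1)$, to all fields with rationally dependent components, and to all Liouville fields. These form a dense $G_\delta$ subset of $\mr^n$. The implication (a)$\Rightarrow$(b) is the argument of \cite{BFZ} with a force added. The new assertions are the converse and the lower bound for $m_*$.
\end{remark}

\begin{remark}
For $n=3$ and $\tb\ne0$, Theorem \ref{thm1} cannot be obtained by inserting an Euler singularity with $b\equiv0$. That would require $\tb\cdot\nabla u=0$, and such flows are globally regular. The time integral in \eqref{smallf} is also essential to the statement. It puts the force on the same footing as small initial data, and prevents a weak force from building up a large flow simply by acting for a long time.
\end{remark}

\begin{remark}
The force is smooth across $T_*$, but our proof does use it. We do not prove blow-up with $f=0$. The case $n=2$, and the system with viscosity instead of magnetic diffusion, are not treated.
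\end{remark}

\noindent{\bf Methodology:} The solution is a sum of localized waves of rapidly increasing frequency. Each wave is switched on with a tiny amplitude and is amplified exponentially by the shear of its predecessor. This strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and was developed for smooth forces in \cite{AB}. The amplitude equation is that of \cite{CC,FV,LH}, with a magnetic damping term. The way in which one shear reproduces the next, including the scalar equation in case (II) of Section \ref{sec3}, comes from \cite{OAI}. No result of these papers is assumed.

The magnetic field creates two difficulties. First, a perturbation of size $\varepsilon$ has growth rates of order $\varepsilon$, while the damping rate is in general of order one. The failure of \eqref{dio} may provide only a single weakly damped direction $k$, and a plane shear by itself does not amplify short waves exponentially. We therefore let the velocity of this shear rotate very slowly around $k$. A rotation of rate $a$ turns a shear of strength $h$ into an instability on the time scale $(ah)^{-1/2}$, during which the cost in \eqref{smallf} is only of order $(a/h)^{1/2}$. The unstable wave vector stays almost orthogonal to $\tb$, so the wave escapes the damping (Lemma \ref{base}).

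Second, the induction equation is parabolic and has to be solved exactly. We expand its solution to high order, including the nonlocal mean field generated by the wave, and then compare with the exact solution (Propositions \ref{wkb} and \ref{step}). The mean stresses in the momentum equation are smooth and small, and go into the force. Smoothing the background at each step, as in Nash's scheme, avoids any loss of derivatives.

Section \ref{sec2} collects the tools. Section \ref{sec3} proves the linear instability, and Section \ref{sec4} contains the nonlinear construction and the proofs of the theorems.

\section{Preliminaries}\label{sec2}

We write $(\nabla u)_{ij}=\partial_ju_i$, $(x\otimes y)_{ij}=x_iy_j$, and $\nabla\cdot(U\wedge y)=\sum_j\partial_j(U_jy-y_jU)$. The $C^N$ norm in $(t,x)$ is denoted by $\|\cdot\|_{N,T}$ on $(-\infty,T]\times\mt^n$ and by $\|\cdot\|_N$ on $\mr\times\mt^n$. Odd and even refer to $x\mapsto-x$. By Sobolev embedding, the Leray projection $\PP$ satisfies
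\begin{equation}\label{leray}
\|\PP w\|_{N,T}\le C_N\|w\|_{N+n,T},\qquad \|w-\PP w\|_{N,T}\le C_N\|\nabla\cdot w\|_{N+n,T}.
\end{equation}
Fix a radial Schwartz function $\varphi$ on $\mr^{1+n}$ with $\hat\varphi=1$ near $0$, and let $\mathcal S_\Theta$ be convolution with $\Theta^{1+n}\varphi(\Theta\,\cdot)$. It preserves parity and the divergence-free condition, and for $\Theta\ge1$,
\begin{equation}\label{smooth}
\|\mathcal S_\Theta u\|_{N+j}\le C_{N,j}\Theta^j\|u\|_N,\qquad \|u-\mathcal S_\Theta u\|_N\le C_{N,j}\Theta^{-j}\|u\|_{N+j}.
\end{equation}

The first lemma compares the propagators of two linear ODEs.

\begin{lemma}\label{pert}
Let $\Phi_0,\Phi$ be the propagators of $y'=A_0(t)y$ and $y'=A(t)y$ on a compact interval, and let $g>0$ be continuous. Suppose that $|\Phi_0(t,t')|\le\Gamma g(t)/g(t')$ for $t'\le t$, and that $\vartheta:=\Gamma\int|A-A_0|\le\frac12$. Then $|\Phi(t,t')-\Phi_0(t,t')|\le2\vartheta\Gamma g(t)/g(t')$ for $t'\le t$.
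\end{lemma}
\begin{proof}
Let $Z=\sup_{t'\le t}|\Phi(t,t')|g(t')/g(t)$. Duhamel's formula gives $|\Phi-\Phi_0|\le\vartheta Zg(t)/g(t')$. Hence $Z\le\Gamma+\vartheta Z$, so $Z\le2\Gamma$.
\end{proof}

The second concerns the induction operator $\cL_Uy=\partial_ty-\Delta y+\nabla\cdot(U\wedge y)$.

\begin{lemma}\label{par}
Let $T\ge0$ and $\|U\|_{0,T}\le\frac14$. If $\cL_Uy=F$ and $y=0$ for $t\le0$, then
\[
\|y\|_{N,T}\le C_N(1+\|U\|_{N+n,T})^{N+n}\Big(\|F\|_{N+n,T}+T\sup_{t\le T}\Big|\int_{\mt^n}F\,dx\Big|\Big).
\]
\end{lemma}
\begin{proof}
Suppose that $\cL_UY=F_0+\nabla\cdot F_1$ and $Y=0$ for $t\le0$. Split $Y=Y_1+Y_2$, where $Y_1$ is the spatial mean. Since $|U\wedge Y_2|\le\frac12|Y_2|$ and $\|Y_2\|_{L^2}\le\|\nabla Y_2\|_{L^2}$,
\[
\frac{d}{dt}\|Y_2\|_{L^2}^2+\frac12\|Y_2\|_{L^2}^2\le C\big(|Y_1|+\|F_0\|_{L^2}+\|F_1\|_{L^2}\big)^2 .
\]
Thus $\sup_t\|Y\|_{L^2}\le C\sup_t(|Y_1|+\|F_0\|_{L^2}+\|F_1\|_{L^2})$. Apply this to the space-time derivatives $Y=\partial^\alpha y$, with $F_0=\partial^\alpha F$ and $F_1=U\wedge\partial^\alpha y-\partial^\alpha(U\wedge y)$. The term $F_1$ contains only lower derivatives of $y$, and the means are controlled by $\frac d{dt}\int y=\int F$. Induction on $|\alpha|\le N+n$ and Sobolev embedding finish the proof.
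\end{proof}

We call $u\in C_c^\infty((0,\infty)\times\mt^n)$ \emph{admissible} if it is odd and divergence-free, and $\|u\|_0\le\frac14$. We associate with it the solution $b$ of $\cL_ub=\tb\cdot\nabla u$ that vanishes for $t\le0$, and put
\begin{equation}\label{deff}
B=\tb+b,\qquad f=\PP(\partial_tu+u\cdot\nabla u-B\cdot\nabla B).
\end{equation}
Then $b$ is even and divergence-free, $f$ is odd, and $(u,B)$ solves \eqref{mhd} with $u_0=b_0=0$. By Lemma \ref{par},
\begin{equation}\label{Bbound}
\|B\|_N\le C_N(1+\|u\|_{N+n+1})^{N+n+1}.
\end{equation}
From here on, constants may depend on $n$, $\tb$ and $m$ unless they are called absolute.

\section{Linear instability}\label{sec3}

\subsection{The reduced equation}

Let $G$ be a large parameter and $e_1,\dots,e_n$ the standard basis. We consider two choices of a vector $c=c_1e_1+c_3e_3$, a number $d$, a function $P$ with $P''=d$, and a number $z_0$:
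\begin{enumerate}[(I)]
\item $c=-e_3$, $d=0$, $P(s)=1/G$, $z_0=(2P/(1+P^2))^{1/2}$;
\item $c=e_1+\beta e_3$, $d=2\beta$, $P(s)=\beta s^2$, $z_0=\sqrt2$, where $G^{-1}\le\beta\le(\log G)^{-4}$.
\end{enumerate}
Case (I) will start the construction, and case (II) will describe all later steps. Put $R=1+P^2$, and let $V$ solve
\begin{equation}\label{scalar}
(RV')'=2(c_1-c_3P)V,\qquad V(0)=1,\quad V'(0)=z_0 .
\end{equation}
Finally, set
\[
z=V'/V,\qquad K=c_1P+c_3+P'z,\qquad J=Rz^2+PP'z-c_1+c_3P .
\]

\begin{lemma}\label{ode}
For large $G$, the following hold in both cases, with $o(1)\to0$ as $G\to\infty$ uniformly in $\beta$.
\begin{enumerate}[(a)]
\item $V>0$, $|z|\le2$ and $V(s')\le(G+2)V(s)$ for $0\le s'\le s\le G+2$.
\item $V(G)\ge\exp(\frac14(\log G)^2)$.
\item At $s=G$, we have $|K|/\sqrt R=1+o(1)$ and $(1-o(1))G^{-2}\le|J|/\sqrt R\le(1+o(1))G^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
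In case (I), $V=e^{z_0s}$ with $z_0\ge G^{-1/2}$, while $K=-1$ and $J=1/G$. All the claims follow.

In case (II), the equation is $((1+\beta^2s^4)V')'=2(1-\beta^2s^2)V$. Thus $V,V'>0$ on $[0,1/\beta]$. For $s\ge1$, a direct computation shows that $Y=sV$ satisfies
\[
\big((s^{-2}+\beta^2s^2)Y'\big)'=2(s^{-2}-s^{-4})Y .
\]
So $Y,Y'>0$ on $[1,\infty)$. This gives $V>0$, $z\ge-1$ and the last inequality in (a). The Riccati equation
\begin{equation}\label{ric}
Rz'=2(1-\beta P)-Rz^2-2PP'z=1-\beta P-J-PP'z
\end{equation}
shows that $z'\le2-z^2$ wherever $z\ge0$. Hence $z\le\sqrt2$.

On $[0,\beta^{-1/2}]$ we have $R\le2$ and $\beta P\le\frac12$. There $(RV'+V)'\ge\frac12(RV'+V)$ and $RV'+V\le5V$. Therefore $V(\beta^{-1/2})\ge\frac15\exp(\frac12\beta^{-1/2})$. Since $(\log G)^2\le\beta^{-1/2}\le G$, (a) implies (b).

Differentiating $J$ and using \eqref{ric}, we find
\[
J'=\Big(2z+\frac{PP'}R\Big)(1-J)+\frac{P'(P'z+\beta)}{R},
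\quad\text{that is,}\quad
\big(V^2\sqrt R\,(J-1)\big)'=\frac{V^2P'(P'z+\beta)}{\sqrt R}.
\]
Now $J(0)=1$ and $|P'(P'z+\beta)|\le6\beta^2(1+s)^2$. Also $(1+s)V(s)\le2GV(G)$ for $s\le G$, by the monotonicity of $V$ on $[0,1]$ and of $Y$ afterwards. Consequently
\[
|J(G)-1|\le\frac{24\beta^2G^2}{P(G)}\int_0^\infty\frac{ds}{\sqrt{1+\beta^2s^4}}\le48\sqrt\beta .
\]
Finally, $P(G)=\beta G^2\in[G,G^2]$ and $K(G)=P(G)+O(\beta G)$. This proves (c).
\end{proof}

\subsection{Amplification and reproduction of a shear}

Given $t_0$ and $a,h>0$, we use the notation
\[
\eta=\sqrt{a/h},\quad\gamma=\sqrt{ah},\quad s=\gamma(t-t_0),\quad T=t_0+\frac{G+2}{\gamma},\quad I=[t_0,T].
\]
Let $S=\operatorname{diag}(\eta,1,\eta,\dots,\eta)$. For a matrix function $D(t)$ and a smooth orthogonal matrix $Q(t)$ with columns $q_1,\dots,q_n$, put
\[
\hat D=\gamma^{-1}S^{-1}Q^TDQS,\qquad\hat W=\gamma^{-1}S^{-1}Q^T\frac{dQ}{dt}S .
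\]
In this rescaling, the off-diagonal entries of the second row are divided by $h$, those of the second column by $a$, and all other entries by $\gamma$.

\begin{definition}
We call $D$ a \emph{$G$-shear of precision $\varrho$} on $I$ if $\eta\le G^{-L}$ and, for some $Q$ and with $c,d$ as in (I) or (II),
\[
|\hat D-D_0|+|\hat W-W_0|\le\varrho\ \text{ on }I,\qquad D_0=e_2\otimes e_1+c\otimes e_2,\quad W_0=(c-de_3)\otimes e_2 .
\]
\end{definition}

Such a $D$ is dominated by the shear $h\,q_2\otimes q_1$. The next lemma produces a growing wave on it. Part (c) will imply that this wave is itself a shear of type (II).

\begin{lemma}\label{kelvin}
There are absolute constants $C_*$ and $L\ge5$ with the following property. If $G$ is large and $D$ is a $G$-shear of precision $2G^{-L}$, then the system
\begin{equation}\label{kel}
\frac{d\xi}{dt}=-D^T\xi,\qquad\frac{dv}{dt}=-Dv+2\frac{\xi\cdot Dv}{|\xi|^2}\xi
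\end{equation}
has a solution on $I$ with $\xi\cdot v=0$ such that:
\begin{enumerate}[(a)]
\item $\frac12\le|\xi|\le G^2$, $|\xi\cdot q_2|\le\eta G$, and $\frac12V(s)\le|v|\le2V(s)$.
\item The propagator of $dx/dt=Dx$ is bounded by $G^{C_*}/\eta$ in both time directions. The propagator of the equation for $v$, from $s'$ to $s\ge s'$, is bounded by $G^{C_*}\eta^{-1}V(s)/V(s')$.
\item At $s=G$, the vectors $q_1^+=\xi/|\xi|$ and $q_2^+=v/|v|$ satisfy
\[
Dq_2^+\in a_+(q_1^++\beta_+q_3^+)+\mr q_2^+,\qquad \tfrac12a\le a_+\le2a,\quad\tfrac12G^{-2}\le\beta_+\le2G^{-1},
\]
for some unit vector $q_3^+$ orthogonal to both.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, exponents $C$ are absolute and independent of $L$, and $L$ is finally taken much larger than all of them. Write $x=QS\hat x$, $v=QS\hat v$ and $\xi=\eta QS^{-1}\hat\xi$. With $'=d/ds$ and $\Lambda=\operatorname{diag}(1,\eta^2,1,\dots,1)$, the equations become
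\[
\hat x'=(\hat D-\hat W)\hat x,\qquad\hat\xi'=-(\hat D-\hat W)^T\hat\xi,\qquad
\hat v'=-(\hat D+\hat W)\hat v+2\frac{\hat\xi\cdot\hat D\hat v}{\hat\xi\cdot\Lambda\hat\xi}\Lambda\hat\xi .
\]
The \emph{model system} is obtained by replacing $(\hat D,\hat W,\eta)$ with $(D_0,W_0,0)$.

The matrix $D_0-W_0=e_2\otimes e_1+d\,e_3\otimes e_2$ has cube zero, so its propagator is $O(G^2)$. The model equation for $\hat\xi$ has the solution $\hat\xi_0=Pe_1-P'e_2+e_3$. Take $\hat\xi(0)=\hat\xi_0(0)$. Lemma \ref{pert} with $g=1$, used in both time directions, gives the first part of (b), and also $\hat\xi=\hat\xi_0+O(G^{C-L})$. The bounds on $\xi$ follow.

Along $\hat\xi_0$, the model equation for $\hat v$ reads
\[
\hat v_2'=-\hat v_1,\qquad\hat v_1'=-2c_1\hat v_2+\frac{2P}R\Psi,\qquad\hat v_3'=(d-2c_3)\hat v_2+\frac2R\Psi,\qquad\hat v_i'=0\ \ (i\ge4),
\]
where $\Psi=-P'\hat v_1+(c_1P+c_3)\hat v_2$. Thus $Y=\hat v_2$ solves the differential equation in \eqref{scalar}, and so $RV^2(Y/V)'$ is constant. Since $R$ is nondecreasing, Lemma \ref{ode}(a) gives
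\[
|Y(s)|+|Y'(s)|\le G^C\frac{V(s)}{V(s')}\big(|Y(s')|+|Y'(s')|\big),\qquad s'\le s .
\]
Integrating the equation for $\hat v_3$, we see that the whole model propagator is bounded by $G^CV(s)/V(s')$. The model conserves $\hat\xi_0\cdot\hat v$, and therefore has the solution
\[
\hat v_0=-V'e_1+Ve_2+(PV)'e_3,\qquad\hat\xi_0\cdot\hat v_0=0 .
\]
The true coefficient matrix differs from the model one by $O(G^{C-L})$. Take $\hat v(0)=\hat v_0(0)$, so that $\xi\cdot v\equiv0$. Lemma \ref{pert} with $g=V$ gives the rest of (b), and $\hat v=\hat v_0+O(G^{C-L}V)$. Since $\eta\le G^{-L}$, it follows that, up to errors $O(G^{C-L})$,
\begin{equation}\label{dirs}
|v|/V=1,\qquad Q^Tq_2^+=e_2,\qquad Q^Tq_1^+=(Pe_1+e_3)/\sqrt R .
\end{equation}
This completes (a).

For (c), let $\mu=(\hat D\hat v)_2/\hat v_2=-z+O(G^{C-L})$. The vector $\hat D\hat v-\mu\hat v$ has second component zero, and $\gamma\eta=a$. Hence
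\[
Dv-\gamma\mu v=aQ(\hat D\hat v-\mu\hat v)=aVQ\big(c-z^2e_1+z(Pz+P')e_3+O(G^{C-L})\big).
\]
By the definitions of $K$ and $J$,
\[
c-z^2e_1+z(Pz+P')e_3=\frac KR(Pe_1+e_3)+\frac JR(-e_1+Pe_3).
\]
By \eqref{dirs}, we get $q_1^+\cdot Dq_2^+=a(K/\sqrt R+O(G^{C-L}))$. The part of $Dq_2^+$ orthogonal to $q_1^+$ and $q_2^+$ has length $a(|J|/\sqrt R+O(G^{C-L}))$. Replace $v$ by $-v$ if $K<0$, and apply Lemma \ref{ode}(c).
\end{proof}

\section{Nonlinear instability}\label{sec4}

\subsection{Approximate solutions}

We now turn a solution of the amplitude equation into a localized wave. If $(w,y)$ is added to a background $(U,\cH)$, the induction equation changes by $\cL_{U+w}y+\nabla\cdot(w\wedge\cH)$. The momentum equation changes by
\[
\cE(U,\cH;w,y)=\partial_tw+U\cdot\nabla w+w\cdot\nabla U+w\cdot\nabla w-\cH\cdot\nabla y-y\cdot\nabla\cH-y\cdot\nabla y .
\]
For $\xi\ne0$, define
\begin{equation}\label{defM}
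\kappa=\frac{(\cH\cdot\xi)^2}{|\xi|^2},\qquad\cM v=-(\nabla U)v+2\frac{\xi\cdot(\nabla U)v}{|\xi|^2}\xi-\kappa v .
\end{equation}

\begin{prop}\label{wkb}
Fix a sequence $(\tau_N)_{N\ge0}$. Let $\Theta\ge2$, and let $I=[t_0,T]\subset(0,\infty)$ have length at most $\Theta$. Assume the following.
\begin{itemize}
\item $U$ is odd, $\cH$ is even, both are divergence-free, $\|U\|_0\le\frac14$, and $\|U\|_N+\|\cH\|_N\le\Theta^{\tau_N}$ for all $N$.
\item $\zeta\in C^\infty(I)$ vanishes near $t_0$, and $|\zeta^{(N)}|\le\Theta^{\tau_N}$ for all $N$.
\item $g$ is continuous on $I$, $0<g\le\Theta$, and $g(t')\le\Theta g(t)$ for $t'\le t$.
\item At $x=0$, the vectors $\xi(t),v(t)$ solve $\xi'=-(\nabla U)^T\xi$ and $v'=\cM v$, with $\xi\cdot v=0$, $\Theta^{-1}\le|\xi|\le\Theta$ and $|v|\le\Theta g$.
\item The propagator of $\nabla U(t,0)$ is bounded by $\Theta$ in both time directions. That of $\cM$ at $x=0$ is bounded by $\Theta g(t)/g(t')$ for $t'\le t$.
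\end{itemize}
Then for each $M\ge2$ there are exponents $\omega\ge4$ and $\omega_N$, depending only on $n$, $M$, $(\tau_N)$ and the index $N$, with the following property. For $\lambda=\Theta^\omega$, there are smooth $w,y,\pi$ on $(-\infty,T]\times\mt^n$, vanishing for $t\le t_0$, such that $w$ is odd, $\|w\|_{N,T}\le\Theta^{\omega_N}$ for all $N$, and for $N\le M$,
\begin{align}
\|w\|_{N,T}+\|y\|_{N,T}&\le\lambda^{N-1/2},\label{w1}\\
|\nabla w(t,0)-\zeta v\otimes\xi|&\le\lambda^{-1/2}\quad\text{on }I,\label{w2}\\
\|\nabla\cdot w\|_{N,T}+\|\cL_{U+w}y+\nabla\cdot(w\wedge\cH)\|_{N,T}&\le\lambda^{N+1-M},\label{w3}\\
\|\cE(U,\cH;w,y)+\nabla\pi\|_{N,T}&\le\lambda^{-1/2}+\lambda^{N+1-M}+\lambda^N\sup_{\operatorname{supp}\zeta'}g.\label{w4}
\end{align}
\end{prop}
\begin{proof}
Call a function \emph{tame} if each space-time derivative $\partial^\alpha$ of it is bounded by $\Theta^{C_\alpha}$, and \emph{$g$-tame} if it is bounded by $\Theta^{C_\alpha}g(t)$. The exponents may depend only on $\alpha$, $n$, $(\tau_N)$ and the place of the function in the construction. As $\Theta\ge2$, constants can be absorbed in them. Since $g\le\Theta$, $g$-tame functions are tame. The $g$-tame class is closed under differentiation and under multiplication by tame functions.

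\medskip\noindent{\it Step 1: Transport near the origin.}
Let $X(t,x_0)$ be the flow of $U$ with $X(t_0,x_0)=x_0$. It is odd. Let $\rho=\Theta^{-C}$ with $C$ large, and let $|x_0|\le\rho$. We have $\nabla U(t,x)=\nabla U(t,0)+O(\Theta^{\tau_2}|x|)$. Lemma \ref{pert} and a continuity argument therefore give $|X(t,x_0)|\le2\Theta|x_0|$, and bound the propagator of $\nabla U$ along this trajectory by $2\Theta$ in both directions.

Each higher derivative of $X$ in $x_0$ solves the same linear equation, with a source built from lower derivatives. So $X$ is tame by Duhamel's formula, and so is its inverse. On the tube $\{(t,X(t,x_0)):|x_0|\le\rho\}$, tameness in $(t,x)$ and in $(t,x_0)$ are thus equivalent.

Define the odd, tame phase $\phi$ on the tube by $\phi(t,X(t,x_0))=\xi(t_0)\cdot x_0$. From now on write $\xi=\nabla\phi$, which agrees with the given vector at $x=0$. With $D_t=\partial_t+U\cdot\nabla$, we have $D_t\phi=0$ and $D_t\xi=-(\nabla U)^T\xi$. The functions $|\xi|^{-2}$, $\kappa$ and $\cM$ are tame. In particular, $\cM(t,X(t,x_0))-\cM(t,0)=O(\Theta^C|x_0|)$.

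After decreasing $\rho$ to another fixed negative power of $\Theta$, Lemma \ref{pert} bounds the propagator of $\cM$ along every trajectory in the tube by $2\Theta g(t)/g(t')$. Differentiating in $x_0$ and using Duhamel's formula again, we obtain:
\begin{equation}\label{tame}
\begin{array}{c}
\text{if $D_tY=\cM Y+F$, where $F$ is $g$-tame and $Y(t_0)/g(t_0)$ is tame,}\\
\text{then $Y$ is $g$-tame.}
\end{array}
\end{equation}
The time derivatives of $Y$ are read off from the equation.

\medskip\noindent{\it Step 2: The profiles.}
We look for
\[
(w,y,\pi)=\sum_{j=1}^M\big(\lambda^{-j}w_j,\ \lambda^{-j-1}y_{j+1},\ \lambda^{-j-1}\pi_{j+1}\big)(t,x,\lambda\phi(t,x)).
\]
The profiles are trigonometric polynomials in the last variable $\theta$, with $g$-tame coefficients that vanish near $t_0$. A bar denotes the mean in $\theta$, and the remainder is called the oscillating part. We require $\bar w_j=0$ and $\bar\pi_{j+1}=0$, and that all oscillating parts be supported in the inner tube $|x_0|\le\rho/2$. The means $\bar y_{j+1}$ live on all of $\mt^n$. On profiles, $\nabla$ acts as $\nabla+\lambda\xi\partial_\theta$ and $\partial_t$ as $\partial_t+\lambda\phi_t\partial_\theta$, while $D_t$ is unchanged.

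Suppose that $w_i,y_{i+1},\pi_{i+1}$ have been found for $i<j$, and put $w_0=0$. We impose four conditions.

First, the coefficient of $\lambda^{1-j}$ in $\nabla\cdot w$ vanishes:
\begin{equation}\label{h1}
\xi\cdot w_j=\psi_j:=-\partial_\theta^{-1}\nabla\cdot w_{j-1}.
\end{equation}
In particular, $\xi\cdot w_1=0$.

Second, the mean of the coefficient of $\lambda^{-j-1}$ in $\cL_{U+w}y+\nabla\cdot(w\wedge\cH)$ vanishes:
\[
\cL_U\bar y_{j+1}=-\nabla\cdot\sum_{i+l=j+1}\overline{w_i\wedge y_l}.
\]
Since $i\ge1$ and $l\ge2$, the right side is already known. It has spatial mean zero. By Lemma \ref{par} and $g(t')\le\Theta g(t)$, the solution with zero initial data is $g$-tame.

Third, the oscillating part of the coefficient of $\lambda^{1-j}$ in the same expression vanishes. The terms containing new profiles are
\[
-|\xi|^2\partial_\theta^2y_{j+1}+\partial_\theta\big((\xi\cdot w_j)\cH-(\xi\cdot\cH)w_j\big).
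\]
In view of \eqref{h1}, this condition has the form
\begin{equation}\label{h2}
\partial_\theta y_{j+1}=-|\xi|^{-2}(\xi\cdot\cH)w_j+\text{known terms of $\theta$-mean zero}.
\end{equation}

Fourth, for $j\ge2$, the oscillating part of the coefficient of $\lambda^{-j}$ in $\cE+\nabla\pi$ vanishes. The quadratic terms containing $w_j$ are $(\xi\cdot w_1)\partial_\theta w_j$, which is zero, and $(\xi\cdot w_j)\partial_\theta w_1$, which is known by \eqref{h1}. The profile $y_{j+1}$ enters only through $-(\cH\cdot\xi)\partial_\theta y_{j+1}$. By \eqref{h2}, the condition becomes
\begin{equation}\label{h3}
D_tw_j+(\nabla U)w_j+\kappa w_j+\xi\,\partial_\theta\pi_{j+1}=F_j,
\end{equation}
where $F_j$ is known, $g$-tame, of $\theta$-mean zero, and supported in the inner tube.

For $j=1$, the coefficient of $\lambda^{-1}$ is the left side of \eqref{h3}, and we prescribe
\[
F_1=\zeta'Y\sin\theta,\qquad D_tY=\cM Y,\qquad Y(t_0,x)=\chi(x/\rho)v(t_0).
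\]
Here $\chi$ is a fixed even cutoff supported in $|x|\le\frac12$, with $\chi(0)=1$. By \eqref{tame}, $Y$ is $g$-tame. Moreover, $Y(t,0)=v(t)$, and $\xi\cdot Y=0$ because $D_t(\xi\cdot Y)=-\kappa\,\xi\cdot Y$.

To solve \eqref{h1} and \eqref{h3}, put $\Pi_j=|\xi|^{-2}(\xi\cdot F_j-D_t\psi_j-\kappa\psi_j)$, and define
\[
D_tw_j=\cM w_j+F_j-\Pi_j\xi,\quad w_j(t_0)=0,\qquad\partial_\theta\pi_{j+1}=\Pi_j-2|\xi|^{-2}\xi\cdot(\nabla U)w_j .
\]
Then \eqref{h3} holds. Also $(D_t+\kappa)(\xi\cdot w_j-\psi_j)=0$, which gives \eqref{h1}. Equation \eqref{h2} now determines the oscillating part of $y_{j+1}$. By \eqref{tame}, the new profiles have all the required properties. For $j=1$ we get $w_1=\zeta Y\sin\theta$. Each step respects the symmetry $(w,y,\pi)(x,\theta)\mapsto(-w,y,\pi)(-x,-\theta)$, so $w$ is odd.

\medskip\noindent{\it Step 3: Estimates.}
A $g$-tame profile evaluated at $\theta=\lambda\phi$ has derivatives of order at most $N$ bounded by $\Theta^C\lambda^Ng(t)$, with $C$ independent of $\lambda\ge1$. For a profile independent of $\theta$, the factor $\lambda^N$ is absent. Choose $\omega$ so that $\lambda^{1/2}$ dominates the finitely many powers of $\Theta$ that occur for $N\le M$. This gives \eqref{w1}, the exponents $\omega_N$, and \eqref{w2}, since $\phi(t,0)=0$.

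The expressions in \eqref{w3} contain only powers $\lambda^{-j}$ with $j\ge M$. The expression in \eqref{w4} consists of three parts: terms independent of $\theta$ and carrying at least one factor $\lambda^{-1}$, terms carrying $\lambda^{-j}$ with $j>M$, and $\lambda^{-1}F_1$. These give the three terms in \eqref{w4}.
\end{proof}

\subsection{The iteration}

For each integer $A\ge m$, we choose below exponents $\sigma_N=\sigma_N(A)\ge2$, nondecreasing in $A$.

\begin{definition}
A \emph{state of order $A$ and size $G$} is an admissible $u$, with its fields $b,B,f$ from \eqref{deff}, together with $t_0\ge1$, $a$, $h$ and $Q$, such that:
\begin{enumerate}[(S1)]
\item $\nabla u(t,0)$ is a $G$-shear of precision $G^{-L}$ on $I=[t_0,T]$;
\item $\int_I\big(|B-(B\cdot q_2)q_2|^2(t,0)+\eta^2G^2\big)\,dt\le G^{-1}$;
\item $\|u\|_N\le G^{\sigma_N}$ for all $N$, and $a,\,a^{-1},\,h,\,h^{-1},\,T\le G^{\sigma_0}$;
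\item $\|u\|_0+\|b\|_{0,T}\le\frac18-G^{-1}$.
\end{enumerate}
\end{definition}

Condition (S2) will keep the magnetic damping of the next wave bounded. The failure of the Diophantine condition is used only in the following lemma.

\begin{lemma}\label{base}
Under the assumptions of Theorem \ref{thm1}, if the exponents $\sigma_N(m)$ are large enough, there are states of order $m$ and arbitrarily large size $G$ with
\begin{equation}\label{base1}
\|u\|_0+\|b\|_0+\int_0^T\|f\|_{H^m}\,dt+\sup_{t\le T}\|f\|_{H^m}\le C/G .
\end{equation}
\end{lemma}
\begin{proof}
Put $\ell=m+2n+1$. Since \eqref{dio} fails for $r=\ell+L$, there are arbitrarily large $G$ and $k\in\mz^n$ with $0<|k|\le G$ and $|\tb\cdot k|\le G^{-\ell-L}$. (If $\tb\cdot k=0$ for some $k\neq0$, keep that $k$ fixed.) Take $t_0=1$, $h=G^{-\ell}$ and $a=h^3G^{-2L}$. Then
\begin{equation}\label{pars}
\eta=hG^{-L},\qquad\gamma=h^2G^{-L},\qquad|\tb\cdot k|\le\eta,\qquad aT\le C\eta G,\qquad\eta^2T\le CG^{1-L}.
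\end{equation}
Choose an orthonormal basis with $q_1(0)=k/|k|$ and $\tb\in\operatorname{span}\{q_1(0),q_2(0)\}$. Let
\[
\Omega=a\big(q_2(0)\otimes q_3(0)-q_3(0)\otimes q_2(0)\big),\qquad Q(t)=e^{t\Omega}Q(0).
\]
Let $\zeta_0\in C_c^\infty(0,T+1)$ equal $1$ on $[1,T]$, with derivatives bounded independently of $G$. Define
\[
u=\zeta_0(t)\Big(\frac h{|k|}\,q_2(t)\sin(k\cdot x)+\Omega\,(\sin x_1,\dots,\sin x_n)^T\Big).
\]
This field is odd and divergence-free. On $I$ we have $\nabla u(t,0)=h\,q_2\otimes q_1+\Omega$. Hence
\[
\hat W=-e_3\otimes e_2+\eta^2e_2\otimes e_3,\qquad\hat D=e_2\otimes e_1+\hat W ,
\]
and (S1) holds in case (I). Condition (S3) holds with exponents independent of $G$.

Next, $\|u\|_\ell\le C/G$, $\|\tb\cdot\nabla u\|_\ell\le C\eta$ and $\|(\tb\cdot\nabla)^2u\|_\ell\le C(\eta^2+a)$. Lemma \ref{par} gives $\|b\|_{\ell-n}\le C\eta$, and (S4) follows. Applying the same lemma to
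\[
\cL_u(\tb\cdot\nabla b)=(\tb\cdot\nabla)^2u-\nabla\cdot\big((\tb\cdot\nabla u)\wedge b\big)
\]
gives $\|\tb\cdot\nabla b\|_m\le C(\eta^2+a)$. The first term of $u$ has no self-interaction, and $|q_2'|=a$. Therefore
\[
\|f(t)\|_{H^m}\le C\big(|\zeta_0'(t)|/G+a+\eta^2\big),
\]
and \eqref{base1} follows from \eqref{pars}. Finally, $|B-(B\cdot q_2)q_2|\le C(\eta+aT)\le C\eta G$ on $I$. So the integral in (S2) is at most $CG^{3-L}\le G^{-1}$.
\end{proof}

\begin{prop}\label{step}
The exponents $\sigma_N(A)$ can be chosen so that Lemma \ref{base} holds and the following is true. For each $A\ge m$ there is $G_*(A)$ such that every state $u$ of order $A$ and size $G\ge G_*(A)$ has a successor $u_+$. This is a state of order $A$ and size $G_+\ge G^2$, with $u_+=u$ for $t\le t_0$, and
\begin{gather}
I_+=[t_0^+,T_+]\subset(t_0,T),\qquad|I_+|\le G_+^{-1},\qquad h_+\ge G_+,\label{st1}\\
\|u_+-u\|_0+\|b_+-b\|_{0,T_+}+(1+T)\|f_+-f\|_{A,T_+}\le G_+^{-1}.\label{st2}
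\end{gather}
\end{prop}
\begin{proof}
Constants $C$ may depend on $A$ but not on the state, and $G$ is large depending on $A$.

\medskip\noindent{\it Step 1: Choice of parameters.}
Put $N_0=A+3n+2$ and $M=2N_0^2$. With $G_+$ still to be fixed, set
\[
h_+=G_+^{2L+10},\qquad\Theta=G_+^{2L+11},\qquad U=\mathcal S_\Theta u,\qquad\cH=\mathcal S_\Theta B .
\]
Let $\zeta$ and $\zeta_1$ be fixed cutoff functions of $s=\gamma(t-t_0)$. We take $\zeta=0$ near $s=0$ and $\zeta=1$ for $s\ge1$, while $\zeta_1=1$ for $s\le G+1$ and $\zeta_1=0$ for $s\ge G+\frac32$.

As long as $\|B\|_0,\gamma\le\Theta$, estimate \eqref{smooth} bounds the derivatives of $U,\cH,\zeta,\zeta_1$ by $\Theta^{\tau_N}$, with $(\tau_N)$ depending only on $n$. Proposition \ref{wkb} then fixes $\omega$ and $\omega_N$ in terms of $A$. Put $\lambda=\Theta^\omega$.

By \eqref{leray}, the wave $w$ of that proposition will satisfy $\|\PP(\zeta_1w)\|_N\le G_+^{\sigma_N-1}$ for all $N$, with exponents $\sigma_N$ depending only on $A$ and $N$. This defines $\sigma_N(A)$. We enlarge these exponents so that they are nondecreasing in $A$, at least $2L+10$, and large enough for Lemma \ref{base}.

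Only now do we fix $G_+$. Let $j_0=\lceil\omega M\rceil+2$. By (S3) and \eqref{Bbound}, we can take $G_+$ to be a power of $G$, with exponent depending only on $A$, such that
\[
\|u\|_{N_0+j_0}+\|B\|_{N_0+j_0}+G^{C_*+3\sigma_0}\le G_+^{1/2}.
\]
Then $\lambda$ is also a fixed power of $G$, and \eqref{smooth} gives
\begin{equation}\label{moll}
\|u-U\|_{N_0}+\|B-\cH\|_{N_0}\le\lambda^{-M},\qquad\|U\|_2\le G_+ .
\end{equation}

\medskip\noindent{\it Step 2: The new wave.}
By (S1), (S3) and \eqref{moll}, $D=\nabla U(t,0)$ is a $G$-shear of precision $2G^{-L}$. Let $(\xi,v_0)$ be the solution of \eqref{kel} given by Lemma \ref{kelvin}, and define $\kappa$ by \eqref{defM} at $x=0$. By Lemma \ref{kelvin}(a), (S4) and \eqref{moll},
\[
\sqrt\kappa\le|B-(B\cdot q_2)q_2|+C\eta G+\lambda^{-M}.
\]
So (S2) yields $\int_I\kappa\,dt\le1$. Put $t_0^+=t_0+G/\gamma$ and
\[
v=\alpha\exp\Big(-\int_{t_0}^t\kappa\Big)v_0,\qquad g=h_+\frac{V(s)}{V(G)},
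\]
where $\alpha>0$ is chosen so that $|v||\xi|=h_+$ at $t_0^+$. Then $v'=\cM v$ and $|v|\le Cg$. Lemmas \ref{ode} and \ref{kelvin} give $g\le CGh_+\le\Theta$ and all the remaining hypotheses of Proposition \ref{wkb}. By Lemma \ref{ode}(a) and (b),
\begin{equation}\label{seed}
\sup_{\operatorname{supp}\zeta'}g\le e^2h_+\exp\big(-\tfrac14(\log G)^2\big)\le\lambda^{-M}.
\end{equation}
Let $w,y,\pi$ be given by Proposition \ref{wkb}, and define
\[
u_+=u+\tilde w,\qquad\tilde w=\PP(\zeta_1w).
\]
By \eqref{leray}, \eqref{w1} and \eqref{w3}, we have $\|\tilde w\|_0\le C\lambda^{-1/2}$. In particular, $u_+$ is admissible.

\medskip\noindent{\it Step 3: The magnetic field and the force.}
Let $T'=t_0+(G+1)/\gamma$, so that $\zeta_1=1$ up to time $T'$. By \eqref{leray} and \eqref{w3},
\begin{equation}\label{ww}
\|\tilde w-w\|_{N_0-n,T'}\le C\lambda^{N_0+1-M}.
\end{equation}
The fields $u,B,U,\cH,w,\tilde w,y$ are all bounded by $C\lambda^{N_0}$ in the norm $\|\cdot\|_{N_0-n,T'}$. The exact increment $\tilde y=b_+-b$ solves $\cL_{u_+}\tilde y=-\nabla\cdot(\tilde w\wedge B)$. Thus
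\begin{align*}
\cL_{u_+}(\tilde y-y)={}&-\big[\cL_{U+w}y+\nabla\cdot(w\wedge\cH)\big]\\
&-\nabla\cdot\big((u_+-U-w)\wedge y+\tilde w\wedge B-w\wedge\cH\big).
\end{align*}
By \eqref{w3}, \eqref{moll} and \eqref{ww}, the right side is at most $C\lambda^{2N_0+1-M}$ in $\|\cdot\|_{N_0-n-1,T'}$. Since $T\le\lambda$ and $M=2N_0^2$, Lemma \ref{par} gives
\[
\|\tilde y-y\|_{A+n+1,T'}\le C\lambda^{N_0^2+2N_0+2-M}\le\lambda^{-2N_0}.
\]
In particular, $\|\tilde y\|_{0,T'}\le C\lambda^{-1/2}$, and
\[
\|\cE(u,B;\tilde w,\tilde y)-\cE(U,\cH;w,y)\|_{A+n,T'}\le C\lambda^{-N_0}.
\]
Now $f_+-f=\PP\,\cE(u,B;\tilde w,\tilde y)$ and $\PP\nabla\pi=0$. Hence \eqref{leray}, \eqref{w4} and \eqref{seed} imply
\[
\|f_+-f\|_{A,T'}\le C\lambda^{-1/2}.
\]
As $\lambda^{1/2}\ge\Theta^2$ and $T\le G_+$, this proves \eqref{st2}, provided that $T_+\le T'$.

\medskip\noindent{\it Step 4: The new shear.}
Take $a_+$, $\beta_+$ and $q_3^+$ from Lemma \ref{kelvin}(c). Then
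\[
G_+^{-1}\le a_+\le G_+,\qquad G_+^{-1}\le\beta_+\le 2G^{-1}\le(\log G_+)^{-4}.
\]
It follows that $\eta_+\le G_+^{-L-9/2}$, $h_+\ge\gamma_+\ge G_+^{L+9/2}$, and
\[
|I_+|=(G_++2)/\gamma_+\le2G_+^{-L-7/2}\le1/\gamma .
\]
So $T_+\le T'$, and \eqref{st1} holds. Conditions (S2)--(S4) for $u_+$ follow from these bounds, from \eqref{st2}, and from $\|u_+\|_N\le G^{\sigma_N}+G_+^{\sigma_N-1}$.

It remains to check (S1). On $I_+$ put $q_1^+=\xi/|\xi|$ and $q_2^+=v/|v|$. At $t_0^+$, complete $q_1^+,q_2^+,q_3^+$ to an orthonormal basis. Continue it by
\[
\frac{dq_i^+}{dt}=-\sum_{j=1,2}\Big(q_i^+\cdot\frac{dq_j^+}{dt}\Big)q_j^+,\qquad i\ge3,
\]
which preserves orthonormality. By \eqref{w2}, \eqref{moll} and \eqref{ww},
\[
\nabla u_+(t,0)=|v||\xi|\,q_2^+\otimes q_1^++D+O(\lambda^{-1/2}).
\]
Write $D_{ij}=q_i^+\cdot Dq_j^+$ and $W_{ij}=q_i^+\cdot dq_j^+/dt$. By \eqref{moll} and the equations for $\xi$ and $v$,
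\[
|D_{ij}|+|W_{ij}|+\Big|\frac d{dt}\log(|v||\xi|)\Big|\le CG_+,\qquad\Big|\frac{dD_{ij}}{dt}\Big|\le CG_+^2 .
\]
The equation for $v$ also gives $W_{12}=D_{12}$ and $W_{i2}=-D_{i2}$ for $i\ge3$. At $t_0^+$, we have $D_{12}=a_+$, $D_{32}=a_+\beta_+$, and $D_{i2}=0$ for $i\ge4$. Hence, throughout $I_+$ and up to errors $O(G_+^3|I_+|)$,
\[
\frac{|v||\xi|}{h_+}=1,\qquad\frac1{a_+}\sum_{i\ne2}D_{i2}e_i=e_1+\beta_+e_3,\qquad\frac1{a_+}\sum_{i\ne2}W_{i2}e_i=e_1-\beta_+e_3 .
\]
After rescaling, the other entries of $D$ and $W$ contribute $O(G_+/\gamma_+)$, and the remainder contributes $O(G_+\lambda^{-1/2})$. The total error is at most $CG_+^{-L-1/2}\le G_+^{-L}$. This is (S1) in case (II).
\end{proof}

\subsection{Proofs for the main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
Start from a state $u^{(0)}$ given by Lemma \ref{base}, of order $A_0=m$ and size $G_0\ge G_*(m)$. Given a state $u^{(j)}$ of order $A_j$ and size $G_j\ge G_*(A_j)$, let $u^{(j+1)}$ be its successor. Put $A_{j+1}=A_j+1$ if $G_{j+1}\ge G_*(A_j+1)$, and $A_{j+1}=A_j$ otherwise. This is legitimate, because a state of order $A$ is also a state of order $A+1$. Since $G_{j+1}\ge G_j^2$, we have $A_j\to\infty$ and $\sum_j G_j^{-1}\le2/G_0$.

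By \eqref{st1}, the intervals $I_j=[t_j,T_j]$ are nested and shrink to a point $T_*$, and $t_j$ increases strictly to $T_*$. For $t\le t_j$, all later velocities coincide with $u^{(j)}$. The same is then true of the magnetic fields and the forces. So they define a smooth solution $(u,B)$ of \eqref{mhd} on $[0,T_*)$, with zero initial perturbation and some force $f$. It is the only smooth solution, by the usual $L^2$ estimate for differences.

By \eqref{st2} and $A_j\to\infty$, the forces $f^{(j)}$ converge to $f$ in $C^N([0,T_*]\times\mt^n)$ for every $N$. By \eqref{base1} and \eqref{st2},
\[
\sup_{t<T_*}\big(\|u\|_{L^\infty}+\|b\|_{L^\infty}+\|f\|_{H^m}\big)+\int_0^{T_*}\|f\|_{H^m}\,dt\le C/G_0 .
\]
Choose $G_0$ so that $C/G_0\le\varepsilon/2$. Extend $f$ smoothly past $T_*$ as a divergence-free field of mean zero, and cut it off shortly after $T_*$. This gives \eqref{smallf}.

Finally, at time $t_j$ we have $u=u^{(j)}$. In the frame of that state, (S1) gives
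\[
q_2\cdot(\nabla u-\nabla u^T)(t_j,0)\,q_1\ge\tfrac12h_j-2a_j\ge\tfrac14h_j\longrightarrow\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If (b) holds for some $m$, then Theorem \ref{thm1} shows that \eqref{dio} holds with $r=m+2n+1+L$. This gives (a) and the lower bound for $m_*$.

Conversely, assume \eqref{dio}, and let $m>2r+4+\frac n2$ be an integer. We follow \cite{BFZ}. With $\delta=\tb\cdot k$ and $\hat u=iY$, the $k$-th Fourier mode of the linearized system solves
\[
Y'=\delta\hat b,\qquad\hat b'=-|k|^2\hat b-\delta Y .
\]
Let $\vartheta=\frac12(1+|\tb|)^{-2}$. The functional $E=|Y|^2+|\hat b|^2+2\vartheta\delta|k|^{-2}\operatorname{Re}(Y\cdot\overline{\hat b})$ is equivalent to $|Y|^2+|\hat b|^2$. By Young's inequality,
\[
E'\le-\vartheta\delta^2|k|^{-2}(|Y|^2+|\hat b|^2).
\]
So the linear propagator of this mode is bounded by $C\exp(-c|k|^{-2r-2}t)$.

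Let $Z=(u,b)$, which has mean zero, and let $X(t)=\sum_k|k||\hat Z(t,k)|$. The nonlinear terms $\mathcal N$ are (projected) divergences of quadratic expressions in $Z$. Hence
\[
\sum_k|k|^{2r+3}|\hat{\mathcal N}|\le CX\sum_k|k|^{2r+4}|\hat Z|\le CX\|Z\|_{H^m}.
\]
Duhamel's formula, integrated in time, gives the first of the following inequalities. The second is the standard $H^m$ energy estimate, based on the commutator inequality of \cite{KP} and on $\|\nabla Z\|_{L^\infty}\le CX$:
\[
\int_0^tX\le C\varepsilon+C\sup_{[0,t]}\|Z\|_{H^m}\int_0^tX,\qquad\sup_{[0,t]}\|Z\|_{H^m}\le C\varepsilon\exp\Big(C\int_0^tX\Big).
\]
For small $\varepsilon$, a continuity argument bounds both left sides by $C\varepsilon$ for as long as the solution exists. The smooth local solution is therefore global, and (b) holds. Taking $r$ close to $r_*$ gives $m_*\le2r_*+5+\frac n2$.
\end{proof}

\end{document}
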